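# Coherent completeness of reductive quotient stacks via a generic matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alper, Hall and Lim conjectured that finiteness of cohomology, formal functions and coherent completeness hold for $[\operatorname{Spec}A/G]$ when $G$ is smooth and geometrically reductive and $A^G$ is complete local. Their main theorem proves this when $A^G$ is artinian or the action is trivial. We give one short proof that covers both cases and proves the whole conjecture. After a standard reduction to $\mathrm{SL}_m$, it uses only commutative algebra and the classical finiteness theorem for invariants.

## 1. Introduction

Let $\mathcal X$ be a noetherian algebraic stack over a ring $R$, and let $\widehat{\mathcal X}$ be its completion along a closed substack $\mathcal Z$. Following [AHL], consider three properties.

- **(F)** *Cohomological properness:* $H^i(\mathcal X,\mathcal F)$ is a finite $R$-module for all coherent $\mathcal F$ and all $i$.
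- **(FF)** *Formal functions:* $H^i(\mathcal X,\mathcal F)\to H^i(\widehat{\mathcal X},\widehat{\mathcal F})$ is bijective for all coherent $\mathcal F$ and all $i$.
- **(CC)** *Coherent completeness:* $\operatorname{Coh}(\mathcal X)\to\operatorname{Coh}(\widehat{\mathcal X})$ is an equivalence.

As in [AHR], a group scheme $G$ over $R$ is *geometrically reductive* if it is affine, flat and finitely presented, and $BG\to\operatorname{Spec}R$ is adequately affine.

**Theorem A.** *Let $R$ be a complete noetherian local ring and $G$ a smooth geometrically reductive group scheme over $R$. Let $G$ act on a finitely generated $R$-algebra $A$, with $A^G=R$. Then $\mathcal X=[\operatorname{Spec}A/G]$ satisfies (F). It satisfies (FF) and (CC) along every nonempty closed substack, in particular along the residual gerbe of its closed point.*

### Previous results

For linearly reductive $G$, Theorem A is due to Alper, Hall and Rydh [AHR, Thm. 1.6]. In that setting, completion along the central fibre was treated earlier in [GZB]. Halpern-Leistner and Preygel treated $BG$ for reductive $G$ defined over a field [HLP, Prop. 4.3.4].

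Theorem A for the residual gerbe is Conjecture 1.1 of Alper, Hall and Lim. Their main theorem [AHL, Thm. 1.2] proves it in two cases: **(1)** $R$ is artinian, and **(2)** $A=R$. They first prove a descent theorem for universally submersive morphisms, using flatification for stacks. They then descend from the linearly reductive case along covers built from parabolic subgroups. In case (1), constructing these covers requires a refined Hilbert–Mumford criterion.

For reductive $G$, property (F) is known in general. It is due to Touzé and van der Kallen over a field [TvdK], and to van der Kallen over a noetherian ring [vdK, Thm. 10.5]. The latter proof uses good filtrations, Grosshans filtrations and resolutions of the diagonal of Grassmannians. Property (FF) is deduced from it in [AHL, §4]; see also [AHTW, §3.2] and [DEG, App. B].

I know of no other proof of [AHL, Thm. 1.2], and of no earlier proof of (CC) in the generality of Theorem A.

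### What is new

We prove (CC) with no restriction on $R$ or on the action. The proof uses no descent theorem, blow-ups, one-parameter or parabolic subgroups, or highest weight theory. It uses none of the results just listed, including the linearly reductive case and van der Kallen's theorem.

The method is to reduce to $G=\mathrm{SL}_m$ and tensor with the coordinate ring $S$ of $m\times m$ matrices. We do this twice.

1. Tensoring with $i+2$ copies of $S$ embeds $H^i(G,M)$ in a finite local cohomology module. This gives a short proof of (F) in §3.
2. Tensoring with one copy of $S$ makes a Mittag-Leffler estimate uniform over a generating family of representations. This gives (CC) in §5.

Sections 2–5 prove the following statement, and §6 deduces Theorem A.

**Theorem B.** *Let $\Lambda$ be a regular domain of finite Krull dimension. Let $G=\mathrm{SL}_m$ act on a finitely generated $\Lambda$-algebra $A$, and let $I\subset A$ be a $G$-stable ideal. Then $[\operatorname{Spec}A/G]$ satisfies (F) over $A^G$. If $A^G$ is $I^G$-adically complete, then (FF) and (CC) hold along $V(I)$.*

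Several of the ideas are classical. The Rees algebra arguments, and the last step of §5, follow Grothendieck [EGA, §§3–5]. Comparing group cohomology with local cohomology of invariants goes back to Ellingsrud and Skjelbred for finite groups [ES]. Adding variables to make an action free outside high codimension is familiar from [To]. Tensoring with one algebra to handle many representations at once is done, with $k[G/U]$, in [vdK].

## 2. The generic matrix

In §§2–5, $G=\mathrm{SL}_m$ over $\mathbb Z$, a $G$-module is a $\mathbb Z[G]$-comodule, and $\otimes$ means $\otimes_{\mathbb Z}$. We use the following terms.

- A *lattice* is a $G$-module that is free of finite rank over $\mathbb Z$.
- A *$G$-algebra* is a finitely generated commutative $\Lambda$-algebra on which $G$ acts by $\Lambda$-algebra automorphisms.
- An *$(A,G)$-module* is a **finite** $A$-module with a compatible $G$-action, that is, a coherent sheaf on $[\operatorname{Spec}A/G]$.

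The sheaf cohomology of an $(A,G)$-module $M$ is $H^i(G,M)$. It is computed by the Hochschild complex $R\Gamma(G,M)=M\otimes\mathbb Z[G]^{\otimes\bullet}$. This complex is $A^G$-linear and exact in $M$. It commutes with direct sums and with inverting invariants.

Reductivity enters only through the basic theorem of invariant theory, due to Hilbert, Nagata, Haboush and Seshadri [Se]. For an arbitrary noetherian base, see [Al, Main Theorem (1), (4), and Thm. 9.7.5].

> **(Inv)** If $A$ is a $G$-algebra and $M$ is an $(A,G)$-module, then $A^G$ is finitely generated over $\Lambda$, the module $M^G$ is finite over $A^G$, and $\operatorname{Spec}A\to\operatorname{Spec}A^G$ is surjective.

Let $S=\mathbb Z[x_{ab}]$ be the coordinate ring of the space of $m\times m$ matrices, on which $G$ acts by left multiplication. The action preserves the grading of $S$ by degree, and $\delta=\det(x_{ab})$ is invariant.

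**Lemma 1.** *Let $N$ be any $G$-module.*

*(a) We have $H^q(G,N\otimes S)[1/\delta]=0$ for $q>0$. Restriction to the matrices $\operatorname{diag}(t,1,\dots,1)$ gives an isomorphism $(N\otimes S)^G[1/\delta]\cong N[t^{\pm1}]$.*

*(b) Evaluation at the identity matrix, $(N\otimes S)^G\to N$, $\phi\mapsto\phi(1)$, is surjective.*

*Proof.* The map $(g,t)\mapsto g\cdot\operatorname{diag}(t,1,\dots,1)$ is a $G$-equivariant isomorphism of schemes $G\times\mathbb G_m\to\mathrm{GL}_m$. Hence $S[1/\delta]=\mathbb Z[G][t^{\pm1}]$, with $\delta=t$. The module $N\otimes\mathbb Z[G]$ has no higher cohomology, and evaluation at $1$ identifies its invariants with $N$ [Ja, I.3.7, I.4.7]. This proves (a).

By (a), each $v\in N$ is the restriction of some $\phi/\delta^k$ with $\phi$ invariant. Then $\phi(1)=v$, which proves (b). ∎

Let $W_d$ be the lattice dual to $S_{\le d}$, the polynomials of degree at most $d$. Then
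$$(N\otimes S_{\le d})^G=\operatorname{Hom}_G(W_d,N).\tag{1}$$
The map corresponding to $\phi$ sends the functional "evaluate at $1$" to $\phi(1)$. So, by Lemma 1(b), every finite subset of a $G$-module lies in the image of a $G$-map from a lattice.

In particular, every $(A,G)$-module is a quotient of some $A\otimes W$, and every $G$-algebra is a quotient of some $\Lambda\otimes\operatorname{Sym}W$, where $W$ is a lattice.

## 3. Finiteness of cohomology

We need an easy case of Grothendieck's finiteness theorem for local cohomology [SGA2, Exp. VIII]. We include the proof.

**Lemma 2.** *Let $C$ be a domain finitely generated over $\Lambda$, let $J\subset C$ be an ideal of height at least $r$, and let $L$ be a finite $C$-module. Suppose that, outside $V(J)$, the ring $C$ is regular and $L$ is locally free. Then $H^q_J(L)$ is a finite $C$-module for $q<r$.*

*Proof.* Write $C=P/\mathfrak q$, where $P$ is a polynomial ring over $\Lambda$, and put $e=\operatorname{ht}\mathfrak q$. The preimage $J'\subset P$ of $J$ has height at least $e+r$. Since $P$ is regular, $H^q_{J'}(P)=0$ for $q<e+r$. Also, $D=R\operatorname{Hom}_P(-,P)$ is a support-preserving duality on the bounded derived category of finite $P$-modules.

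We have $\operatorname{Ext}^q_P(L,P)=0$ for $q<e$, because $\mathfrak qL=0$. At a point of $V(\mathfrak q)\setminus V(J')$, the ideal $\mathfrak q$ is generated by a regular sequence of length $e$, and $L$ is free over $C$. So $\operatorname{Ext}^q_P(L,P)$ is supported on $V(J')$ for $q>e$.

Truncation therefore gives a triangle $E[-e]\to DL\to T$, where $E$ is a finite module and $T$ is supported on $V(J')$. Dualizing and applying $R\Gamma_{J'}$ gives a triangle
$$DT\longrightarrow R\Gamma_J(L)\longrightarrow R\operatorname{Hom}_P\big(E,R\Gamma_{J'}(P)\big)[e].$$
The last term has no cohomology in degrees below $r$. Hence $H^q_J(L)\cong H^q(DT)$ for $q<r$, and this module is finite. ∎

**Proposition 3.** *If $A$ is a $G$-algebra and $M$ is an $(A,G)$-module, then each $H^i(G,M)$ is finite over $A^G$.*

*Proof.* By (Inv), we need only consider $i\ge1$.

*Step 1: reductions.* We may replace $A$ by a $G$-algebra $\Lambda\otimes\operatorname{Sym}W$ that surjects onto it. So assume that $A$ is a regular domain of finite dimension. An exact sequence $0\to M'\to A\otimes W\to M\to0$ gives an exact sequence
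$$H^i(G,A\otimes W)\to H^i(G,M)\to H^{i+1}(G,M').$$
By induction on projective dimension, treating all $i$ at once, we may assume that $M$ is projective over $A$.

Now fix $i$ and put
$$r=i+2,\qquad B=A\otimes S^{\otimes r},\qquad N=M\otimes S^{\otimes r},\qquad C=B^G.$$
By (Inv), $C$ is a finitely generated domain over $\Lambda$, and $N^G$ is finite over $C$. Let $J\subset C$ be the ideal generated by the $r$ determinants $\delta_1,\dots,\delta_r$.

*Step 2: $J$ has height at least $r$.* The ring $S/(\delta)$ is flat over $\mathbb Z$, and the determinant is irreducible over every field. So tensoring with $S/(\delta)$ takes domains to domains. Thus $B/(\delta_1,\dots,\delta_j)$ is a domain for $0\le j\le r$, and $\delta_{j+1}$ is nonzero in it when $j<r$.

It follows that $\delta_1,\dots,\delta_r$ is a regular sequence in $B$. It also follows that the ideals $\mathfrak p_j=C\cap(\delta_1,\dots,\delta_j)B$ form a chain of primes
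$$0=\mathfrak p_0\subsetneq\mathfrak p_1\subsetneq\dots\subsetneq\mathfrak p_r.$$
By (Inv), a prime of $C$ containing $J$ is contracted from a prime of $B$. It therefore contains $\mathfrak p_r$.

*Step 3: $H^{i+1}_J(N^G)$ is finite over $C$.* Apply Lemma 1(a) to the $j$-th copy of $S$. This gives compatible isomorphisms
$$C[1/\delta_j]\cong(A\otimes S^{\otimes(r-1)})[t^{\pm1}],\qquad N^G[1/\delta_j]\cong(M\otimes S^{\otimes(r-1)})[t^{\pm1}].$$
The first is a regular ring, and the second is a projective module over it. Since $i+1<r$, Lemma 2 applies.

*Step 4: comparison.* Let $K$ be the Hochschild complex of $N$. It lies in nonnegative degrees, its terms are flat $B$-modules, and the $\delta_j$ form a regular sequence in $B$. Hence $R\Gamma_J(K)$ has no cohomology in degrees below $r$.

By Lemma 1(a), the cohomology of $\tau_{\ge1}K$ is supported on $V(J)$. So $R\Gamma_J(\tau_{\ge1}K)=\tau_{\ge1}K$. Applying $R\Gamma_J$ to the triangle $N^G\to K\to\tau_{\ge1}K$ now gives an exact sequence
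$$0=H^i_J(K)\longrightarrow H^i(G,N)\longrightarrow H^{i+1}_J(N^G).$$
By Step 3, $H^i(G,N)$ is finite over $C$.

Finally, $C$ and $H^i(G,N)$ are nonnegatively graded by total degree in the matrix variables. Their parts of degree zero are $A^G$ and $H^i(G,M)$. So $H^i(G,M)$ is finite over $A^G$. ∎

This proves (F) in Theorem B.

## 4. Formal functions

Fix a $G$-algebra $A$ and a $G$-stable ideal $I$, and put $\mathcal X=[\operatorname{Spec}A/G]$. A *formal module* is an inverse system $(M_n)_{n\ge0}$ of $(A,G)$-modules with $M_n=M_{n+1}/I^nM_{n+1}$. The completion of an $(A,G)$-module $M$ is $\widehat M=(M/I^nM)_n$.

We use the standard description of sheaves on a completed noetherian stack. The category $\operatorname{Coh}(\widehat{\mathcal X})$ is the category of formal modules [Co1, Thm. 2.3], and
$$R\Gamma(\widehat{\mathcal X},\widehat M)=R\varprojlim_n R\Gamma(G,M/I^nM).\tag{2}$$
Formula (2) holds because, on affine schemes smooth over $\mathcal X$, the sheaves $M/I^nM$ have surjective transition maps and no higher cohomology. Their limit is therefore also their derived limit.

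The Rees algebra $\widetilde A=\bigoplus_{n\ge0}I^n$ is a $G$-algebra. Write $\mathfrak a_n=(I^n)^G$ and $\mathfrak a=I^G$. By (Inv), the ring $\widetilde A^G=\bigoplus_n\mathfrak a_n$ is noetherian, and it is generated over $A^G$ in degrees $1,\dots,b$ for some $b$. Hence
$$\mathfrak a_n\subset\mathfrak a^{\lceil n/b\rceil}.\tag{3}$$

**Proposition 4.** *If $A^G$ is $\mathfrak a$-adically complete, then (FF) holds. In particular, $M^G=\varprojlim_n(M/I^nM)^G$ for every $(A,G)$-module $M$.*

*Proof.* By (2), we must show that $R\varprojlim_nR\Gamma(G,I^nM)=0$. Fix $i$ and put $L_n=H^i(G,I^nM)$. By the Milnor sequence, it suffices to show that $\varprojlim L_n=\varprojlim^1L_n=0$.

By Proposition 3, each $L_n$ is finite over $A^G$, hence $\mathfrak a$-adically complete and separated. Fix $n$. By Proposition 3 for $\widetilde A$, the $\widetilde A^G$-module $\bigoplus_{k\ge n}L_k$ is generated in degrees at most some $c$. So for $k\ge c$, the image of $L_k\to L_n$ lies in $\mathfrak a_{k-c}L_n$. By (3), these images tend to zero $\mathfrak a$-adically as $k\to\infty$.

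Separatedness now gives $\varprojlim L_n=0$. For any $(y_k)\in\prod_kL_k$, the series $x_n=\sum_{k\ge n}y_k|_{L_n}$ converges in $L_n$, and $x_n-x_{n+1}|_{L_n}=y_n$. Thus $\varprojlim^1L_n=0$. ∎

## 5. Coherent completeness

The next two results need no completeness hypothesis.

**Lemma 5.** *Let $(M_n)$ be a formal module. There is an integer $c\ge0$ such that every element of $M_1^G$ that lifts to $M_{c+1}^G$ also lifts to $\varprojlim_nM_n^G$.*

*Proof.* Multiplication by $a\in I^k$ on $M_{n+k}$ kills $I^nM_{n+k}$, so it induces a map $a\colon M_n\to M_{n+k}$. These maps commute with the transition maps. Put
$$Q_n=\ker(M_{n+1}\to M_n)=I^nM_{n+1}.$$
Then $Q=\bigoplus_nQ_n$ is an $(\widetilde A,G)$-module, generated by $Q_0=M_1$. By Proposition 3, $H^1(G,Q)$ is a noetherian $\widetilde A^G$-module.

Consider the connecting maps $\partial\colon M_n^G\to H^1(G,Q_n)$. By naturality, $\partial(ay)=a\,\partial(y)$ for $a\in\mathfrak a_k$. Their images therefore form a graded submodule of $H^1(G,Q)$. Choose $c\ge0$ so that this submodule is generated in degrees at most $c$.

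Let $x\in M_{n+c}^G$. We can write $\partial x=\sum_ja_j\,\partial y_j$, where $y_j\in M_{n_j}^G$, $n_j\le c$, and $a_j\in\mathfrak a_{n+c-n_j}\subset I^n$. Then $x-\sum_ja_jy_j$ is killed by $\partial$, so it lifts to some $x'\in M_{n+c+1}^G$. Since each $a_j$ lies in $I^n$, the elements $x$ and $x'$ have the same image in $M_n$.

Starting from any $x_1\in M_{1+c}^G$, repeat this step to obtain $x_n\in M_{n+c}^G$ for all $n\ge1$. The images of the $x_n$ in $M_n^G$ form a compatible sequence, which lifts the image of $x_1$ in $M_1^G$. ∎

We want a lattice $W$ with compatible maps to all the $M_n$ whose images generate them. Applying Lemma 5 to $(M_n\otimes W^\vee)$ is circular: $c$ depends on $W$, while $W$ must be large enough to generate $M_{c+1}$. Tensoring with $S$ gives a single $c$ for all the lattices $W_d$.

**Proposition 6.** *For every formal module $(M_n)$, there are a lattice $W$ and compatible surjections of $(A,G)$-modules $A\otimes W\to M_n$.*

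*Proof.* The system $(M_n\otimes S)_n$ is a formal module for the $G$-algebra $A\otimes S$ and the ideal $I\otimes S$. Let $c$ be the integer that Lemma 5 gives for this system.

Let $v\in M_1$. Lift it to $v'\in M_{c+1}$. By Lemma 1(b), there is $\phi\in(M_{c+1}\otimes S)^G$ with $\phi(1)=v'$. By the choice of $c$, the image of $\phi$ in $(M_1\otimes S)^G$ is the first term of a compatible sequence
$$\psi_n\in(M_n\otimes S)^G\qquad(n\ge1).$$
In particular, $\psi_1(1)=v$.

Choose $d$ with $\psi_1\in M_1\otimes S_{\le d}$, and discard from every $\psi_n$ its terms of degree greater than $d$. The resulting elements are still compatible. They are still invariant, because $G$ preserves the grading of $S$. The element $\psi_1$ is unchanged. By (1), we obtain compatible $G$-maps $W_d\to M_n$, and $v$ lies in the image of $W_d\to M_1$.

Do this for finitely many $v$ that generate $M_1$ over $A$, and let $W$ be the direct sum of the resulting lattices. The maps $A\otimes W\to M_n$ are surjective modulo $I$. Since $I^nM_n=0$, they are surjective. ∎

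**End of the proof of Theorem B.** Assume that $A^G$ is $I^G$-adically complete. It remains to prove (CC).

*Full faithfulness.* For $(A,G)$-modules $M$ and $N$, we must show that
$$\operatorname{Hom}_{A,G}(M,N)\longrightarrow\varprojlim_n\operatorname{Hom}_{A,G}(M,N/I^nN)$$
is bijective. For $M=A\otimes W$ with $W$ a lattice, this is Proposition 4 applied to $W^\vee\otimes N$. Every $M$ is the cokernel of a map between two such modules, and both sides turn cokernels in $M$ into kernels. The general case follows.

*Essential surjectivity.* Given a formal module $(M_n)$, choose compatible surjections $E=A\otimes W\to M_n$ by Proposition 6. We recall how to form their kernel as a formal module.

Let $\widehat A$ be the $I$-adic completion of $A$. Then $\varprojlim M_n$ is a finite $\widehat A$-module whose reduction modulo $I^n$ is $M_n$. Let $K$ be the kernel of the surjection $\widehat A\otimes_AE\to\varprojlim M_n$. Its image in $E/I^kE$ is the $(A,G)$-module $K_k=\ker(E/I^kE\to M_k)$. By the Artin–Rees lemma, $K/I^nK=K_k/I^nK_k$ for $k\gg n$. So $(K/I^nK)_n$ is a formal module, and we have equivariant exact sequences
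$$K/I^nK\to E/I^nE\to M_n\to0.$$

Apply Proposition 6 to $(K/I^nK)_n$. We obtain an $(A,G)$-module $E'$ and a termwise exact sequence
$$\widehat{E'}\to\widehat E\to(M_n)\to0.$$
By full faithfulness, the first map is the completion of a map $u\colon E'\to E$. Hence $(M_n)$ is the completion of $\operatorname{coker}u$. ∎

## 6. Proof of Theorem A

Let $R$, $G$ and $A$ be as in Theorem A. We rewrite $\mathcal X$ as a quotient by $\mathrm{SL}_m$, using three standard facts.

1. Since $G$ is smooth and geometrically reductive, $G^\circ$ is reductive and $G/G^\circ$ is finite étale [Al, §9.7].
2. A reductive group scheme is étale locally split, and a split one is a base change of a Chevalley group over $\mathbb Z$ [Co2, §§5.1, 6.1].
3. A quasi-compact, quasi-separated, adequately affine morphism of algebraic spaces is affine [Al, Thm. 4.3.1].

*A faithful representation.* Since $R$ is henselian, $G^\circ$ splits over a finite étale local $R$-algebra $R'$. So $G^\circ_{R'}$ has a faithful representation on a finite free $R'$-module $V$. The map $\pi\colon BG^\circ_{R'}\to BG$ is finite étale. Hence $\pi_*(\mathcal O\oplus V)$ is a representation of $G$ on a finite free $R$-module.

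This representation is faithful. Indeed, a scheme-valued point of $G$ acting trivially on $\pi_*\mathcal O=R'\otimes_RR[G/G^\circ]$ lies in $G^\circ$. And $G^\circ$ acts faithfully on $\pi_*V$, because $\pi^*\pi_*V\to V$ is surjective and $R'$ is faithfully flat over $R$. Adding the inverse of the determinant character gives a monomorphism $G\to\mathrm{SL}_{m,R}$ for some $m$.

*Change of group.* The diagonal action of $G$ on $\operatorname{Spec}A\times_R\mathrm{SL}_{m,R}$ is free. Its quotient $Y$ is therefore a quasi-separated algebraic space of finite type over $R$, and $[Y/\mathrm{SL}_m]\cong\mathcal X$. The map $Y\to BG$ is affine, and $BG\to\operatorname{Spec}R$ is adequately affine. So $Y\to\operatorname{Spec}R$ is adequately affine, and $Y=\operatorname{Spec}A'$ by fact 3. Moreover,
$$(A')^{\mathrm{SL}_m}=\Gamma(\mathcal X,\mathcal O_{\mathcal X})=R.$$

*Conclusion.* By Cohen's structure theorem, $R$ is a quotient of a regular local ring $\Lambda$, and $A'$ is then finitely generated over $\Lambda$. A nonempty closed substack of $\mathcal X$ is defined by a proper $\mathrm{SL}_m$-stable ideal $I\subset A'$. The ideal $I^{\mathrm{SL}_m}=I\cap R$ lies in the maximal ideal of $R$, so $R$ is complete with respect to it. Theorem B gives (F), (FF) and (CC). ∎

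Taking $R$ artinian, or $A=R$, gives the two cases of [AHL, Thm. 1.2].

**Remarks.**

1. Smoothness of $G$ was used only to construct a faithful representation. Theorem A therefore holds for every geometrically reductive closed subgroup scheme of $\mathrm{GL}_{n,R}$.
2. The hypothesis on $\Lambda$ was used only in §3. Van der Kallen's theorem [vdK, Thm. 10.5], applied to the square-zero extension $A\oplus M$, gives Proposition 3 for any noetherian $\Lambda$. With that input, §§4–5 prove Theorem B over every noetherian ring. This is not needed for Theorem A.
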